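# Finite-order solutions of the discrete Painlevé equations and the equivalence of the Nevanlinna and entropy tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every birational difference equation with finite-order coefficients has many global meromorphic solutions, with growth bounded in terms of the degrees of its iterates. In particular, every discrete Painlevé equation has finite-order meromorphic solutions through every initial value, as predicted by Ablowitz, Halburd and Herbst. For second-order equations, the algebraic entropy equals the least exponential growth rate of a nondegenerate admissible solution. We also show that $q$-Painlevé VI has solutions meromorphic on all of $\mathbb C^*$ with arbitrary initial value, and that Painlevé VI transcendents are limits of such solutions. This answers two questions of Dreyfus and Heu for $|q|\ne1$.

## 1. Introduction

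Let $\mathcal F$ be the field of meromorphic functions of finite order on $\mathbb C$. We study

$$w(z+1)=\Phi(z,w(z)),\qquad \Phi\in\mathcal F(\xi_1,\dots,\xi_N)^N\ \text{ birational in }\xi. \tag{1}$$

A *solution* is a meromorphic map $w$ on $\mathbb C$ for which the right side is defined, and (1) holds, off a discrete set.

For $n\in\mathbb Z$ let $\Phi_n$ be the $n$-step map, so that $w(z+n)=\Phi_n(z,w(z))$ wherever the right side is defined. Let $d_n$ be the degree of $\Phi_n(z,\cdot)$ on $\mathbb P^N$ for generic $z$. Then $d_{m+n}\le d_md_n$. Put

$$D(r)=\max_{|n|\le r}d_n,\qquad h=\lim_{n\to+\infty}\tfrac1n\log d_n .$$

The number $h$ is the *algebraic entropy* [BV].

Let $T(r,w)$ be the Nevanlinna characteristic of $[1:w]$. Let $K$ be the field generated over $\mathbb C(z)$ by the coefficients of $\Phi$ and their integer shifts. A solution is *nondegenerate* if its components are algebraically independent over $K$. It is *admissible* if $T(r,a)=o(T(r,w))$ for all $a\in K$. For rational coefficients, nondegenerate implies admissible. For a scalar second-order equation, nondegenerate means that the solution satisfies no first-order algebraic difference equation over $K$.

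### Previous results

Ablowitz, Halburd and Herbst [AHH] proposed the existence of sufficiently many finite-order solutions as a difference analogue of the Painlevé property. The main results since then are necessary conditions for special forms of equation. Halburd and Korhonen [HK] proved that if $y(z+1)+y(z-1)=R(z,y)$ has an admissible finite-order solution, then either $y$ satisfies a Riccati equation or the equation reduces to one of a short list of linear and Painlevé-type equations.

Much less is known about existence. Finite-order solutions are known for classes of linear equations [CR] and for equations solved by elliptic or other special functions. Global meromorphic solutions have been built from asymptotic data for first-order equations (see [HKLM]) and for equations of types $P_{\rm I}$ and $P_{\rm II}$ [Sh]. To my knowledge, it was not known whether even the first discrete Painlevé equation

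$$y(z+1)+y(z)+y(z-1)=\frac{az+b}{y(z)}+c \tag{2}$$

has a finite-order solution for general $a,b,c$.

Dreyfus and Heu [DH, Introduction] asked whether $qP_{\rm VI}$ has meromorphic solutions with prescribed initial value on a connected $q$-invariant domain, and whether meromorphic solutions have limits as $q\to1$. Series and Riemann–Hilbert methods give two-parameter families of solutions [JNS, JR, DR]. In [DR] these are meromorphic on a slit plane minus four $q$-orbits, for $0<q<1$ and nonresonant parameters. Convergence as $q\to1$ for a related class of isomonodromic deformations is proved in [LTX].

### New results

Fix a closed vertical strip $\Sigma$ of positive width less than $1$.

**Theorem A.** *Let $g\in\mathcal F^N$ and $0\ne\varphi\in\mathcal F$. Then (1) has a nondegenerate admissible solution $w$ such that*

$$\|(w-g)/\varphi\|\le1\quad\text{on }\Sigma \tag{3}$$

*and $T(r,w)=O(r^CD(r))$ for some $C$.*

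Taking $g$ and $\varphi$ polynomial, one can prescribe any finite jets at finitely many interior points of $\Sigma$. Condition (3) gives a precise meaning to "sufficiently many solutions". With this meaning, the finite-order test is equivalent to the degree test in every dimension.

**Theorem B.** *$D(r)$ is polynomially bounded if and only if, for all $g$ and $\varphi$ as above, (1) has a finite-order solution satisfying (3).*

For second-order equations a single solution suffices.

**Theorem C.** *Let $N=2$. Every nondegenerate admissible solution satisfies*

$$\liminf_{r\to\infty}\frac{\log T(r,w)}{r}\ge h,$$

*and the solutions of Theorem A satisfy $\log T(r,w)=(h+o(1))r$. Moreover, the following are equivalent:*

1. *$h=0$;*
2. *$d_n\le d_1n^2$ for all $n\ge1$;*
3. *there is a nondegenerate admissible solution of finite order.*

The dichotomy between exponential and at most quadratic degree growth was known for autonomous maps [DF] and for equations with a space of initial conditions [Ma].

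In continuous time, the equations in Sakai's classification [Sa] have coefficients that are rational in $z$, rational in $e^{\lambda z}$, or elliptic. Takenawa [Ta] proved that $d_n=O(n^2)$ for all of them; for (2) see also [OTGR]. Theorem A therefore gives:

**Corollary D.** *Every additive, multiplicative or elliptic discrete Painlevé equation, including (2), has nondegenerate admissible meromorphic solutions of finite order through every initial value $(z_0,w_0)\in\mathbb C\times\mathbb C^2$.*

For $q$-difference equations one also wants solutions that are single-valued in $t=q^z$.

**Theorem E.** *Let $q\in\mathbb C^*$ with $|q|\neq1$, and let $\Phi\in\mathbb C(t,\xi)^N$ be birational in $\xi$. For every $(t_0,\xi_0)\in\mathbb C^*\times\mathbb C^N$, the equation $w(qt)=\Phi(t,w(t))$ has a solution meromorphic on $\mathbb C^*$ with $w(t_0)=\xi_0$. If the degrees grow polynomially, as for $qP_{\rm VI}$, it can be chosen so that $w(e^z)$ has finite order.*

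Following [DH], put $\Theta_i=1+(q-1)\theta_i/2$, let a bar denote $t\mapsto qt$, and write $qP_{\rm VI}$ as

$$\bar y=\frac{(X-t\Theta_0)(X-t/\Theta_0)}{y\,(X-\Theta_\infty/q)(X-1/\Theta_\infty)},\qquad 1+(q-1)\bar y\bar Z=\frac{(\bar y-qt\Theta_t)(\bar y-qt/\Theta_t)}{q(\bar y-1)(\bar y-qt)X}, \tag{4}$$

where

$$X=\frac{(y-1)(y-t)(1+(q-1)yZ)}{(y-\Theta_1)(y-1/\Theta_1)}.$$

Its formal limit as $q\to1$ is the Hamiltonian system $P_{\rm VI}$ for $(y,Z)$. As in [DH, §4], assume $\theta_0\theta_1\theta_t\ne0$ and $\theta_\infty\ne1$.

**Theorem F.** *Let $\operatorname{Re}\lambda>0$, $q=e^{\lambda\epsilon}$ and $\Omega=\mathbb C^*\setminus e^{\lambda\mathbb R}$. Every meromorphic solution $(y,Z)$ of $P_{\rm VI}$ on $\Omega$ is the limit, as $\epsilon\downarrow0$, of solutions $(y_\epsilon,Z_\epsilon)$ of (4) that are meromorphic on $\mathbb C^*$. The convergence is locally uniform on $\Omega$ in the family of Okamoto spaces. In particular, $y_\epsilon\to y$ locally uniformly in the spherical metric, including at the poles.*

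I do not determine the least possible order in Corollary D, or whether a single solution suffices in Theorem B when $N\ge3$.

**Method.** We solve a nonlinear gluing problem on one fundamental strip, allowing many poles inside it. This is in the spirit of the grafting method of Taubes and Donaldson, as used in [Go]. We then control the continuation of the solution by potential theory. The lower bound in Theorem C adapts Xie's use of big divisors in arithmetic dynamics [Xi].

## 2. Conventions

Write $z=x+iy$ and $\langle z\rangle=2+|z|$. The letter $C$ denotes constants, independent of $z,n,k$, that may change from line to line. Let $\operatorname{Ar}(r,w)$ be the Fubini–Study area of $[1:w]$ over $|z|<r$, normalized so that lines have area $1$. Then

$$T(r,w)=\int_0^r\operatorname{Ar}(s,w)\,\frac{ds}s+O(1).$$

Put $V_p=\{|x|<\langle y\rangle^{-p}\}$.

**Lemma 1.** *Let $0\neq f\in\mathcal F$.*

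(a) *For almost every $x_0\in\mathbb R$ and all large $p$, $|\log|f||\le\langle y\rangle^p$ on $x_0+V_p$.*

(b) *For almost every $\zeta\in\mathbb C$ there is $C$ with $|\log|f(\zeta+n+ik)||\le\langle n+ik\rangle^C$ for all $n,k\in\mathbb Z$.*

(c) *Given $r_0>0$, there is $C$ such that every $a\in\mathbb C$ is the centre of a circle of radius less than $r_0$ on which $|\log|f||\le\langle a\rangle^C$.*

*Proof.* Let $a_j$ be the zeros and poles of $f$. For large $s$, the radii $\langle a_j\rangle^{-s}$ have arbitrarily small sum. By Hadamard's minimum modulus theorem [Ti, §8.71], $|\log|f(z)||\le\langle z\rangle^C$ outside the discs with these centres and radii. This gives (c).

By Borel–Cantelli, almost every vertical line, and almost every translate of $\mathbb Z+i\mathbb Z$, avoids the $a_j$ and meets only finitely many of the doubled discs. This gives (a) and (b). ∎

We often substitute $w=g+\varphi\tilde w$ with $g\in\mathcal F^N$ and $0\ne\varphi\in\mathcal F$. This turns (1) into an equation of the same kind with the same degrees $d_n$.

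## 3. Solving the equation on a strip

**Proposition 2.** *After a real translation of $z$, we have $\Sigma\subset\{0<x<1\}$, and for some $p$ there is a meromorphic map $w$ on*

$$S=\{-\langle y\rangle^{-p}<x<1+\langle y\rangle^{-p}\}$$

*with the following properties.*

(i) *Equation (1) holds for $z\in V_p$.*

(ii) *$\|w\|\le1$ on $\Sigma$.*

(iii) *There is an entire function $W_0\not\equiv0$ of finite order such that $W=(W_0,W_0w)$ is holomorphic on $S$ and $\log\|W\|\le\langle y\rangle^C$.*

*Proof.* **Step 1: normalization.** Choose $c\in\mathbb C^N$ at which $\Phi$, viewed over $\mathcal F$, is regular with invertible Jacobian. Put $c_1(z)=\Phi(z,c)$ and $A(z)=\partial_\xi\Phi(z,c)$. Then

$$\Phi(z,c+A^{-1}\xi)=c_1+\xi+R(z,\xi).$$

Here $R$ is a quotient of polynomials in $\xi$ over $\mathcal F$. The denominator equals $1$ at $\xi=0$, and the numerator vanishes there to order two.

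Choose an entire $\Delta\not\equiv0$ of finite order such that $\Delta A^{-1}$ and $\Delta(z)c_1(z-1)$ are entire. Apply Lemma 1(a) to $\Delta$, to the nonzero entries and coefficients of $A^{\pm1},c_1,R$, and to their shifts by $\pm1$. Choose $x_0$ with $\Sigma\subset\{x_0<x<x_0+1\}$, and translate it to $0$.

For a large integer $p$, put $V=V_p$, $G=\exp\langle y\rangle^p$ and $\eta=2^{-p}$. We may assume:

- $\Sigma\subset\{3\eta\le x\le1-3\eta\}$;
- on $V$, the functions $\Delta^{\pm1},A^{\pm1},c_1$ and their shifts by $\pm1$ are bounded by $G$;
- on $|x|\le2$, the functions $\Delta$, $\Delta A^{-1}$ and $\Delta(z)c_1(z-1)$ are bounded by $G$;
- for $z\in V$ and $\|\xi\|\le1/G$, the function $R$ is holomorphic and $\|\partial_\xi R\|\le G\|\xi\|$.

**Step 2: splitting.** Let $\mathcal B$ be the Banach space of holomorphic $f:V\to\mathbb C^N$ with norm $\|f\|_{\mathcal B}=\sup\langle y\rangle^p\|f\|$. Let $\beta=\beta_0(x\langle y\rangle^p)$, where $\beta_0$ is smooth, equals $0$ on $(-\infty,-\frac12]$ and equals $1$ on $[\frac12,\infty)$.

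The function $f\bar\partial\beta$ is bounded by $C\|f\|_{\mathcal B}$ and is supported in $V$, which has finite area. Its Cauchy transform $\kappa$ is therefore bounded by $C\|f\|_{\mathcal B}$. Put

$$f_-=\beta f-\kappa,\qquad f_+=(\beta-1)f-\kappa .$$

These depend linearly on $f$ and are holomorphic on $V\cup\{x<0\}$ and $V\cup\{x>0\}$ respectively. They satisfy

$$f=f_--f_+\ \text{ on }V,\qquad \sup\|f_\pm\|\le C_0\|f\|_{\mathcal B}.$$

Let $E(z)=\delta\exp(-z^{4p})$. Fix $\delta>0$ so small that

$$\langle y\rangle^pG\,|E|\le\tfrac14(C_0+1)^{-2}\quad\text{on }V. \tag{5}$$

On $|x|\le2$, the function $E$ is bounded and $|E|^{-1}\le C\exp(2y^{4p})$.

**Step 3: meromorphic cutoffs.** Let $P(z)=z^{8p+1}+C_1z$. For $|x|\le2$,

$$\operatorname{Re}P(z)=x\big(C_1+(8p+1)y^{8p}+O(\langle y\rangle^{8p-2})\big).$$

Choose $C_1$ so that the bracket is at least $1+y^{8p}$. For $M>0$ put

$$\psi_0=\Delta e^{-MP(z-2\eta)},\qquad \psi_1=\Delta e^{MP(z-1+2\eta)},\qquad \chi_j=\frac{\psi_j}{1+\psi_j},$$

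and $\tau_M=\exp(-M\eta(1+y^{8p})/2)$. For large $M$, the following quantities are at most $\tau_M$:

$$|\chi_0-1|,\ |\chi_1|\ \text{ on }V;\qquad |\chi_0|,\ |\chi_1-1|\ \text{ on }V+1;\qquad |\chi_0/\Delta|,\ |\chi_1/\Delta|\ \text{ on }\Sigma. \tag{6}$$

**Step 4: contraction.** For $f\in\mathcal B$ define, on $S$,

$$u_0=c+A^{-1}Ef_+,\qquad u_1(z)=(c_1+Ef_-)(z-1),\qquad w=\chi_0u_0+\chi_1u_1 .$$

For $z\in V$ put

$$\alpha_0(f)=E(z)^{-1}A(z)\,(w-u_0)(z),\qquad \alpha_1(f)=E(z)^{-1}(w-u_1)(z+1).$$

These are affine in $f$. By (6) they are bounded by $C\tau_MG^2e^{2y^{4p}}(1+\|f\|_{\mathcal B})$, with $C$ independent of $M$. So for large $M$, the maps $\alpha_j:\mathcal B\to\mathcal B$ have norm and Lipschitz constant at most $\frac18$ on the unit ball.

On $V$ we have $w(z)=c+A^{-1}E(f_++\alpha_0)$ and $w(z+1)=c_1+E(f_-+\alpha_1)$. Hence (i) is equivalent to

$$f=\alpha_0(f)-\alpha_1(f)+E^{-1}R\big(z,E(f_++\alpha_0(f))\big).$$

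By (5) and the bound on $\partial_\xi R$, the last term is defined on the unit ball of $\mathcal B$, with norm and Lipschitz constant at most $\frac14$. The right side is therefore a contraction of that ball. Its fixed point gives (i).

On $\Sigma$ we have $\|w\|\le\sum_j|\chi_j/\Delta|\,\|\Delta u_j\|\le C\tau_MG$, which gives (ii) for large $M$. Since each $\Delta u_j$ is holomorphic on $S$, (iii) holds with $W_0=(1+\psi_0)(1+\psi_1)$. ∎

## 4. Growth

Represent $\Phi_n$ by a tuple $F_n(z,X)=(F_n^0,\dots,F_n^N)$ of forms of degree $d_n$ in $X\in\mathbb C^{N+1}$. Take the forms coprime over the field of meromorphic functions, with entire coefficients having no common zero. Take $F_0=X$.

**Lemma 3.** *There are subharmonic functions $s_n\not\equiv-\infty$ on $\mathbb C$ such that $U_n(z,X)=\log\|F_n(z,X)\|+s_n(z)$ satisfies*

$$U_n(z,X)\le d_n\log\|X\|+D(|n|)\,(|n|+\langle z\rangle)^C. \tag{7}$$

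*Moreover, for almost every $(\zeta,b)\in\mathbb C\times\mathbb C^N$ there is $C$ such that, for all $n,k\in\mathbb Z$,*

$$F^0_n(\zeta,(1,b))\neq0,\qquad U_n(\zeta+ik,(1,b))\ge-D(|n|)\,\langle n+ik\rangle^C. \tag{8}$$

We call such pairs $(\zeta,b)$ *general*.

*Proof.* We treat $n\ge0$. For $n\le0$, apply the same argument to the inverse equation with step $-1$.

For a form or an $(N+1)$-tuple of forms $P$ of degree $d$, let $m(P)$ be the mean of $\log\|P\|$ over the unit sphere. We use the standard comparison between the supremum norm and the Mahler measure:

$$\log\|P(X)\|\le m(P)+d\,(\log\|X\|+c_N), \tag{9}$$

where $c_N$ depends only on $N$.

Represent $\Phi(z,\cdot)$ and its inverse by tuples $F$ and $\tilde F$ with entire finite-order coefficients, where $\deg F=d_1$. Then $F(z,\tilde F(z,X))=J(z,X)X$ for a nonzero form $J$. Choose a unit vector $X_0$ with $j(z):=J(z,X_0)\not\equiv0$.

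By Gauss's lemma,

$$F_n(z+1,F(z,X))=G_n(z,X)\,F_{n+1}(z,X),$$

where $G_n$ is a nonzero form with entire coefficients. Define subharmonic functions by

$$s_0=0,\qquad s_{n+1}(z)=s_n(z+1)+m(G_n(z,\cdot)),$$

and put $\mu_n(z)=m(F_n(z,\cdot))+s_n(z)$. Writing $P=F_n(z+1,\cdot)$, we have

$$\mu_{n+1}(z)=m(P\circ F)+s_n(z+1),\qquad \mu_n(z+1)=m(P)+s_n(z+1).$$

Apply (9) to $P$ and to $P\circ F$:

$$m(P\circ F)\le m(P)+d_n(m(F)+c_N),$$

$$m(P)+d_n\,m(J)=m(P\circ F\circ\tilde F)\le m(P\circ F)+d_nd_1(m(\tilde F)+c_N).$$

It follows that

$$\mu_n(z+1)+d_n\big(\log|j(z)|-\langle z\rangle^C\big)\le\mu_{n+1}(z)\le\mu_n(z+1)+d_n\langle z\rangle^C .$$

Iterate from $\mu_0=0$. The upper bound and (9) give (7). The lower bound and Lemma 1(b) give, for almost every $\zeta$,

$$\mu_n(\zeta+ik)\ge-D(n)\langle n+ik\rangle^C.$$

Fix such a $\zeta$. By (9), the functions

$$\lambda_{n,k}(X)=c_N+\log\|X\|+\frac{\mu_n(\zeta+ik)-U_n(\zeta+ik,X)}{d_n}$$

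on $\mathbb P^N$ are nonnegative with mean $c_N$. Hence $\sum_{n,k}\langle n+ik\rangle^{-3}\lambda_{n,k}$ is finite almost everywhere. This proves the inequality in (8). The conditions $F_n^0\ne0$ remove only a further null set. ∎

**Proposition 4.** *For all $g$ and $\varphi$ there is a solution of (1) satisfying (3) and $T(r,w)=O(r^CD(r))$.*

*Proof.* By substitution we may assume $g=0$ and $\varphi=1$. Choose a general pair $(\zeta,b)$ with $\zeta\in\operatorname{int}\Sigma$, $|\operatorname{Im}\zeta|<1$ and $\|b\|<\frac12$. Let $\sigma$ be a nonzero constant multiple of $\sinh\pi(z-\zeta)$ with $|\sigma|\le\frac12$ on $\Sigma$.

Substitute $w=b+\sigma\tilde w$ and apply Proposition 2 to the equation for $\tilde w$. We obtain $w$ on $S$ with properties (i)–(iii) and

$$w(\zeta+ik)=b\qquad(k\in\mathbb Z).$$

By (8), $F_n^0(z,(1,w(z)))\not\equiv0$. So $w_n(z)=\Phi_n(z,w(z))$ is meromorphic on $S$. By (i), $w_n(z+1)=w_{n+1}(z)$ on $V_p$. Hence $w(z+n):=w_n(z)$ defines a solution on $\mathbb C$.

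To estimate its area, consider the subharmonic function on $S$

$$v_n(z)=U_n(z,W(z))=U_n(z,(1,w(z)))+d_n\log|W_0(z)|.$$

Its Riesz measure $\nu_n$ dominates the Fubini–Study area measure of $w_n$, because $s_n$ is subharmonic.

Put $y_k=\operatorname{Im}\zeta+k$ and $\eta_k=(|k|+5)^{-p}$, and let

$$Q_k=\{0\le x\le1,\ |y-y_k|\le\tfrac12\},\qquad R_k=\{-\eta_k<x<1+\eta_k,\ |y-y_k|<2\}\subset S.$$

By (7) and (iii), $v_n\le D(|n|)\langle n+ik\rangle^C$ on $R_k$.

Fix $r_0<\operatorname{dist}(\zeta,\partial\Sigma)$. Lemma 1(c) gives a circle about $\zeta+ik$, of radius less than $r_0$, on which $\log|W_0|\ge-\langle k\rangle^C$. The function $U_n(z,(1,w(z)))$ is subharmonic in $\operatorname{int}\Sigma$. By the maximum principle and (8), this circle contains a point $z_*$ with

$$v_n(z_*)\ge-D(|n|)\langle n+ik\rangle^C.$$

The Green function $\mathcal G$ of $R_k$ with pole $z_*$ is at least $c\eta_k$ on $Q_k$, with $c>0$ independent of $n$ and $k$. Indeed, by monotonicity in the domain it is uniformly bounded below on $\{\frac18\le x\le\frac78,\ |y-y_k|\le1\}$. Near the vertical sides, compare it with the logarithmic barrier in a tangent disc of radius $\frac12$.

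The Poisson–Jensen inequality $\int\mathcal G\,d\nu_n\le\sup_{R_k}v_n-v_n(z_*)$ now gives

$$\text{area of $w$ over }(Q_k+n)\ \le\ \nu_n(Q_k)\ \le\ D(|n|)\langle n+ik\rangle^C .$$

The squares $Q_k+n$ tile the plane, and $D(r+C)=O(D(r))$ by submultiplicativity. Summing gives $\operatorname{Ar}(r,w)=O(r^CD(r))$. The bound on $T$ follows. ∎

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** It remains to arrange nondegeneracy and admissibility. Enlarge $K$ by adjoining $\varphi$, the components of $g$, and their shifts. By substitution we may then assume $g=0$ and $\varphi=1$.

The elements of $K$ have order at most some $\rho$. Also, $K$ lies in the fraction field of a $\mathbb C$-algebra $\mathcal R$ of entire functions of countable dimension. Let $e_1,e_2,\dots$ be a $\mathbb C$-basis of $\mathcal R[\xi]$.

Choose a closed strip $\Sigma'\supset\Sigma$ of width less than $1$ that contains an open strip $\Sigma''$ at positive distance from $\Sigma$. For $k\ge1$ choose distinct points $z_k\in\Sigma''$ and vectors $b_k$ with $\|b_k\|<1$ such that:

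- $|\operatorname{Im}z_k-k^{1/(\rho+1)}|<1$;
- $b_k=0$ for even $k$;
- $\det\big(e_i(z_{2j-1},b_{2j-1})\big)_{i,j\le m}\ne0$ for every $m$.

This is possible by induction, because a nontrivial linear combination of the $e_i$ cannot vanish on an open set. Put

$$B(z)=1+\delta\sum_k\frac{4^{-k}}{z-z_k},\qquad g_1=\frac{\delta}{B}\sum_k\frac{4^{-k}b_k}{z-z_k},\qquad\varphi_1=\frac1{3B}.$$

The two series have bounded proximity functions and polynomially many poles, so they have finite order. We have $g_1(z_k)=b_k$ and $\varphi_1(z_k)=0$. For small $\delta>0$, we also have $\|g_1\|+|\varphi_1|\le1$ on $\Sigma$.

Apply Proposition 4 to $(\Sigma',g_1,\varphi_1)$. The resulting solution satisfies $\|w\|\le1$ on $\Sigma$ and $w(z_k)=b_k$. By the determinant condition, no nonzero element of $\mathcal R[\xi]$ vanishes along $w$. So $w$ is nondegenerate. Its first component is nonzero and vanishes at every $z_{2j}$, so $T(r,w)\ge cr^{\rho+1}$ for large $r$. So $w$ is admissible. ∎

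**Proof of Theorem B.** One direction follows from Theorem A.

For the other, choose $a\in\operatorname{int}\Sigma$ such that, with $a_n=a+in$, the components of $F_n(a_n,\cdot)$ are coprime for every $n\in\mathbb Z$. This excludes only countably many $a$. The common zero sets of these tuples have codimension at least two. We may therefore choose $b$ and $v\ne0$ so that the projective line through $b$ with direction $v$ misses all of them.

The rational curve $\zeta\mapsto[F_n(a_n,(1,b+v/\zeta))]$ then has area $d_n$. Choose a compact annulus $\Lambda_n\subset\mathbb C^*$ that carries more than half of this area.

For numbers $0<\epsilon_n\le1$, put

$$\varphi(z)=\frac{\sinh\pi(z-a)}{\pi},\qquad g(z)=b+v\,\varphi(z)\sum_{n\in\mathbb Z}\frac{(-1)^n\epsilon_n}{(z-a_n)^2}.$$

Both have finite order, since $\varphi g$ is entire of exponential type. Any $w$ satisfying (3) obeys

$$w(a_n+\epsilon_n\zeta)=b+v/\zeta+O(\epsilon_n)$$

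near $\Lambda_n$ as $\epsilon_n\to0$. The implied constant depends neither on $w$ nor on the other $\epsilon_m$.

We can therefore choose each $\epsilon_n$ so small that, for every such $w$, the curve $\Phi_n(z,w(z))$ has area at least $d_n/2$ over $|z-a_n|<1$. If $w$ is a solution, this gives

$$d_n\le2\operatorname{Ar}(2|n|+|a|+1,\,w).$$

If $w$ also has finite order, the right side is polynomially bounded. ∎

## 6. Proof of Theorem C

Let $N=2$. A plane birational map has the same degree as its inverse, so $d_{-n}=d_n$.

**Lemma 5.** *If $w$ is a nondegenerate admissible solution, then for all $m,n\ge1$,*

$$\liminf_{r\to\infty}\frac{\log T(r,w)}r\ \ge\ \frac1{\max(m,n)}\log\frac{d_{m+n}}{(\sqrt{d_m}+\sqrt{d_n})^2}. \tag{10}$$

*Proof.* Choose a smooth projective surface $Y$ over $K$ with a birational morphism $p_0:Y\to\mathbb P^2_K$ such that $p_j=\Phi_j\circ p_0$ is a morphism for $j=m,-n$. The classes $L_j=p_j^*\mathcal O(1)$ are nef, and

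$$L_j^2=1,\qquad L_0\cdot L_m=d_m,\qquad L_0\cdot L_{-n}=d_n,\qquad L_m\cdot L_{-n}=d_{m+n}.$$

Take positive integers $\alpha,\beta,\gamma$ with $\gamma(\alpha d_m+\beta d_n)=\alpha\beta\,d_{m+n}$. By scaling, the ratio $\alpha/\beta$ can be any positive rational number. Put $L=\alpha L_m+\beta L_{-n}$. Then

$$(L-\gamma L_0)^2=\alpha^2+\beta^2+\gamma^2>0,\qquad (L-\gamma L_0)\cdot L>0 .$$

By Riemann–Roch, $k(L-\gamma L_0)$ has a nonzero section $s$ over $K$ for some $k\ge1$.

Let $X_0,X_1,X_2$ be the coordinates of $p_0$, and put $t_i=sX_i^{k\gamma}\in H^0(Y,kL)$. Let $M=(M_\nu)$ be the monomials of bidegree $(k\alpha,k\beta)$ in the coordinates of $p_m$ and $p_{-n}$. These sections generate $kL$, so the section ring of $kL$ is finite over $K[M]$. Hence each $t_i$ satisfies an equation

$$t_i^e+P_1(M)t_i^{e-1}+\dots+P_e(M)=0,$$

where $P_j$ is a form of degree $j$ over $K$.

By nondegeneracy, $\xi\mapsto w$ embeds the function field of $Y$ in the field of meromorphic functions. After trivializing $kL$ generically, the $t_i$ and $M_\nu$ become nonzero meromorphic functions. Multiply them by a common factor so that the $M_\nu$ are entire without common zeros.

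Let $c_1,c_2,\dots$ be the finitely many coefficients of all the $P_j$. Choose $a_0$ so that $\mathbf a=(a_0,a_0c_1,a_0c_2,\dots)$ is entire without common zeros. The usual bound for the roots of a monic polynomial gives $|a_0t_i|\le C\|\mathbf a\|\,\|M\|$. In particular, the $a_0t_i$ are entire. Take logarithms, average over $|z|=r$ and use admissibility:

$$\gamma\,T(r,w)\le\alpha\,T(r,w(\cdot+m))+\beta\,T(r,w(\cdot-n))+o(T(r,w)).$$

Since $\operatorname{Ar}(r,w(\cdot+j))\le\operatorname{Ar}(r+|j|,w)$, we have $T(r,w(\cdot+j))\le(1+o(1))T(r+|j|,w)$. With $\ell=\max(m,n)$, it follows that

$$\liminf_{r\to\infty}\frac{T(r+\ell,w)}{T(r,w)}\ge\frac\gamma{\alpha+\beta}=\frac{d_{m+n}}{(1+\alpha/\beta)d_m+(1+\beta/\alpha)d_n}.$$

Let $\alpha/\beta\to\sqrt{d_n/d_m}$ and iterate in $r$. This gives (10). ∎

Take $m=n\to\infty$ in (10). The right side tends to $h$, which proves the lower bound in Theorem C. Theorem A gives the matching upper bound.

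For the equivalences, $2\Rightarrow3$ follows from Theorem A, and $3\Rightarrow1$ from the lower bound. If $h=0$, Theorem A gives a solution for which the left side of (10) is zero. Then $\sqrt{d_{m+n}}\le\sqrt{d_m}+\sqrt{d_n}$ for all $m,n\ge1$, so $d_n\le d_1n^2$. ∎

## 7. Single-valued solutions of $q$-difference equations

Let $\Phi$ be as in Theorem E. Passing to the inverse equation if necessary, assume $|q|>1$. Call $(t,\xi)$ *regular* if $\Phi$ is holomorphic there and $\partial_\xi\Phi$ is invertible. Let $\Gamma$ be a circle centred at $0$, and let $\mathbb A$ be the closed annulus between $\Gamma$ and $q\Gamma$.

**Proposition 6.** *Let $Q\subsetneq\mathbb A$ be compact, and let $Y\subset Q\cap\operatorname{int}\mathbb A$ be finite. Let $f$ be a $\mathbb C^N$-valued map, holomorphic near $Q$ and smooth on $\partial\mathbb A$. Suppose that for $t\in\Gamma$ the point $(t,f(t))$ is regular and $f(qt)=\Phi(t,f(t))$.*

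*Then $f$ is a uniform limit on $Q$ of solutions $w$ that are meromorphic on $\mathbb C^*$ and agree with $f$ on $Y$. If the degrees grow polynomially, we may require $w(e^z)$ to have finite order.*

*Proof.* Fix $\log q$ and write $t=q^z$. Choose a general pair $(\zeta,b)$ in the sense of Lemma 3 with $q^\zeta\in\operatorname{int}\mathbb A\setminus Q$. Add $q^\zeta$ to $Q$ and $Y$, and put $f=b$ near it. Fix another point $a\in\operatorname{int}\mathbb A\setminus Q$.

*Approximation.* There are rational maps $R$, equal to $f$ on $Y$, that tend to $f$ uniformly on $Q$ and in $C^1(\partial\mathbb A)$. To see this, extend $f$ smoothly with compact support so that $\bar\partial f$ vanishes near $Q$ and is flat along $\partial\mathbb A$. Cut off $\bar\partial f$ near $\partial\mathbb A$ and take the Cauchy transform. This gives $C^1$ approximations that are holomorphic near $Q\cup\partial\mathbb A$. Then apply Runge's theorem and Lagrange interpolation.

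*Linearization.* The map $\mathcal E(v)(t)=v(qt)-\Phi(t,v(t))$ is $C^1$ from a neighbourhood of $f$ in the Sobolev space $H^1(\partial\mathbb A)^N$ to $H^1(\Gamma)^N$. It vanishes at $f$. Its derivative there is the surjection

$$\mathcal Lu=u(qt)-A(t)u(t),$$

where $A$ is smooth and invertible.

Let $B_m\subset H^1(\partial\mathbb A)^N$ be the closed subspace of boundary values of maps that vanish on $Y$ and are holomorphic in $\operatorname{int}\mathbb A$ except for a pole of order at most $m$ at $a$. By Runge's theorem, $\bigcup_mB_m$ is dense.

For $u$ holomorphic in the annulus, write $u=u_++u_-$ for its nonnegative and negative Laurent parts. The map $u\mapsto u_+(qt)+u_-(t)$ identifies such $u$ with $H^1(\Gamma)^N$. Under this identification, $\mathcal L$ equals $\Pi_+-A\Pi_-$ plus a compact operator, where $\Pi_\pm$ are the Fourier projections. This operator is Fredholm, because $A$ is invertible and $[A,\Pi_\pm]$ is compact.

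Thus $\mathcal L(B_0)$ is closed and has finite codimension. Since $\bigcup_m\mathcal L(B_m)$ is dense, $\mathcal L|_{B_m}$ is onto for some $m$.

*Correction.* By the implicit function theorem, for $R$ close to $f$ there is $u\in B_m$ with $\mathcal E(R+u)=0$, and $u\to0$ as $R\to f$. The maximum principle for $(t-a)^mu$ shows that $u\to0$ uniformly on $Q$.

Put $w=R+u$. By regularity and Morera's theorem, the equation and its local inverse continue $w$ across $\partial\mathbb A$. Since $w(q^\zeta)=b$, all the maps $\Phi_n(t,w(t))$ are defined. They continue $w$ to a solution on $\mathbb C^*$.

*Growth.* Let $W$ be an entire lift of $[1:w(q^z)]$ with $W(\zeta)=(1,b)$. Apply Jensen's formula to $U_n(z,W(z))$, using (7) and (8). For each fixed $r_0$, the area of $w(q^z)$ over $|z-\zeta-n|<r_0$ is at most $D(|n|)\langle n\rangle^C$. For large $r_0$, these discs and their translates by the periods $2\pi i\mathbb Z/\log q$ cover $\mathbb C$. Hence polynomial degree growth gives finite order. ∎

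**Proof of Theorem E.** For all but finitely many $t$, the nonregular points over $t$ lie in a proper algebraic subset of $\mathbb C^N$. Choose $\Gamma$ avoiding the exceptional $t$, with $t_0\in\operatorname{int}\mathbb A$.

The nonregular set has real codimension at least two in $\Gamma\times\mathbb C^N$. By general position there is a smooth $f$ on $\Gamma$ with regular graph. Define $f$ on $q\Gamma$ by the equation, and put $f=\xi_0$ near $t_0$. Apply Proposition 6 with $Q=Y=\{t_0\}$. ∎

## 8. Proof of Theorem F

Let $\Psi$ be the map $(t,q,y,Z)\mapsto(qt,q,\bar y,\bar Z)$ defined by (4). We use three known facts.

**(F1)** For $t\ne0,1$, on the chart $U=\{(y,Z)\in\mathbb C^2:y\ne0,1,t\}$, the map $\Psi$ is holomorphic at $q=1$ and

$$\Psi=\mathrm{id}+(q-1)\,t\,\mathcal V+O((q-1)^2),$$

where $\mathcal V=\partial_t+\cdots$ is the $P_{\rm VI}$ vector field [DH, §§2.3, 3.3]. Holomorphy can be read from (4): at $q=1$ we have $X=(y-t)/(y-1)\ne0,1$ and $\bar y=y$, and the right side of the second equation is $1$.

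**(F2)** Blowing up the Hirzebruch surface $\mathbb F_2$ at eight points gives a smooth projective family $\mathcal X$ of surfaces $\mathcal X_{t,q}$ over a Zariski neighbourhood of $\{q=1,\ t\ne0,1\}$. For very general $(t,q)$, the map $\Psi:\mathcal X_{t,q}\to\mathcal X_{qt,q}$ is an isomorphism. The complement of $U$ in $\mathcal X_{t,1}$ consists of eight $(-1)$-curves and five $(-2)$-curves. Okamoto's space $\mathrm{Oka}_t$ is the complement of these five curves, and $y$ extends to a morphism $\mathcal X\to\mathbb P^1$ [DH, §4].

**(F3)** The field $\mathcal V$ is holomorphic on $\bigcup_t\mathrm{Oka}_t$. Each solution over a simply connected domain in $\mathbb C\setminus\{0,1\}$ is a holomorphic section of this family [Ok].

**Step 1: $\Psi$ is holomorphic near every point of $\mathrm{Oka}_t$.** Let $\iota:\mathcal X\to\mathbb P^M$ be a fibrewise embedding, and put $H=\iota^*\mathcal O(1)$. The rational map $\iota\circ\Psi$ is given by sections of a line bundle $H'$ whose base locus has codimension at least two.

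By (F1), on $\mathcal X_{t,1}$ these sections equal the coordinates of $\iota$ times a single section of $H'-H$ that has no zeros on $U$. Let $F$ be its effective divisor. The base locus meets $\mathcal X_{t,1}$ exactly in the support of $F$.

The intersection numbers of $H$ and $H'$ with the canonical class of a fibre are constant in the family. By (F2) they are equal on a very general fibre. Hence $K_{\mathcal X_{t,1}}\cdot F=0$.

The canonical class has degree $0$ on the five $(-2)$-curves and degree $-1$ on the eight other curves. So $F$ is supported on the five, which proves the claim. By continuity, the expansion in (F1) holds in local coordinates at every point of $\mathrm{Oka}_t$.

**Step 2: an exact local solution.** This is a small-step existence argument of the kind in [FS].

Write $t=e^{\lambda s}$. Then $\Omega$ becomes a horizontal strip, and multiplication by $q$ becomes $s\mapsto s+\epsilon$. Choose $\varrho$ so that the given solution lies in $U$ along the segment $\operatorname{Re}\lambda s=\varrho$ of this strip. For a compact interval $I$ of heights and small $\eta>0$, it lies in $U$ over the closure of

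$$P=\{\operatorname{Im}s\in\operatorname{int}I,\ |\operatorname{Re}\lambda s-\varrho|<\eta\}.$$

Use the initial value $c$ of nearby $P_{\rm VI}$ solutions as a coordinate, with $c=0$ the given solution. By (F1), equation (4) becomes

$$c(s+\epsilon)-c(s)=\epsilon^2\mathcal N(s,c(s),\epsilon), \tag{11}$$

where $\mathcal N$ is holomorphic and bounded for $s\in P$ and small $c,\epsilon$.

The difference operator on the left has a right inverse $H^\infty(P)\to H^\infty(P\cup(P+\epsilon))$ of norm $O(1/\epsilon)$. To construct it, let $\beta$ be a smooth function of $\operatorname{Re}\lambda s$, equal to $0$ near and beyond the left side of $P$, and to $1$ near and beyond the right side. For $u\in H^\infty(P)$ put

$$c_0(s)=\sum_{j\ge1}(\beta u)(s-j\epsilon)-\sum_{j\ge0}((1-\beta)u)(s+j\epsilon).$$

Then $c_0(s+\epsilon)-c_0(s)=u(s)$ and $\|c_0\|=O(\|u\|/\epsilon)$. Moreover,

$$\bar\partial c_0=\sum_{j\in\mathbb Z}(u\bar\partial\beta)(s+j\epsilon)$$

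is $\epsilon$-periodic and $O(\|u\|/\epsilon)$.

The Cauchy kernel $\epsilon^{-1}\cot(\pi s/\epsilon)$ of the cylinder $\mathbb C/\epsilon\mathbb Z$ has $L^1$ norm $O(1)$ on bands of bounded height. Subtracting from $c_0$ the convolution of this kernel with $\bar\partial c_0$ gives the required right inverse. The contraction principle now solves (11) on $P$ with $c=O(\epsilon)$.

**Step 3: globalization.** Let $\Gamma=\{|t|=e^\varrho\}$, moved slightly if necessary to avoid the finitely many exceptional values of $t$ from Section 7. Let $I'\subset\operatorname{int}I$ be a compact interval, and let $Q$ be the part of $\mathbb A$ where $\operatorname{Im}s\in I'$.

For small $\epsilon$, the solution from Step 2 has regular graph near $Q$, by (F1). Extend it smoothly around $\Gamma$ with regular graph, by general position, and to $q\Gamma$ by the equation. Proposition 6 gives a solution $w_\epsilon$, meromorphic on $\mathbb C^*$, that is within $O(\epsilon)$ of $(y,Z)$ on $Q$.

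**Step 4: propagation.** Fix a compact subset of $\{\operatorname{Im}s\in I'\}$. Its points are reached from $Q$ in $O(1/\epsilon)$ steps of $\Psi^{\pm1}$. By (F3), the corresponding part of the $P_{\rm VI}$ solution lies in a compact subset of $\bigcup_t\mathrm{Oka}_t$.

By Step 1, near this compact set $\Psi^{\pm1}$ has Lipschitz constant $1+O(\epsilon)$. In a smooth local trivialization of $\mathcal X$ in the $q$-direction, it differs from the time $\pm\epsilon$ flow of $\lambda t\mathcal V$ by $O(\epsilon^2)$. The discrete Gronwall inequality shows that $w_\epsilon$, viewed as a section of $\mathcal X$, stays within $O(\epsilon)$ of the given solution on the compact set.

Finally, let $I'$ exhaust the interval of heights and make a diagonal choice as $\epsilon\downarrow0$. ∎
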